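\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\bC}{{\mathbb C}}\newcommand{\bQ}{{\mathbb Q}}\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}\newcommand{\cC}{{\mathcal C}}\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}\newcommand{\cG}{{\mathcal G}}\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}\newcommand{\cEnd}{{\mathcal E}nd}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Spec}{Spec}
\newtheorem{Th}{Theorem}
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}[pr]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[pr]{Remarks}
\numberwithin{equation}{section}

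\begin{document}

\title[The Hodge structure on the periodic cyclic homology]{The Hodge structure on the periodic cyclic homology of two-dimensional Calabi-Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a smooth and proper DG algebra over $\bC$ which is connected and Calabi-Yau of dimension two. Assume that its perfect derived category admits a Bridgeland stability condition. No embedding into the derived category of a variety is assumed. We prove that the Chern character maps the topological K-theory of $A$ onto a lattice in the periodic cyclic homology $HP_*(A)$. Together with the Hodge filtration, this lattice is a pure polarizable Hodge structure, as predicted by Katzarkov, Kontsevich and Pantev, and it satisfies the Hodge conjecture. As an application, the Gauss-Manin connection of a family of such algebras underlies a polarizable variation of Hodge structure and is of geometric origin.
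\end{abstract}

\maketitle

\section{Introduction}

Katzarkov, Kontsevich and Pantev (\cite{kkp}) conjectured that the periodic cyclic homology of a smooth and proper DG algebra over $\bC$ is a polarizable Hodge structure. Much of the de Rham side of this picture is established. Kaledin proved the Hodge-to-de Rham degeneration (\cite{ka}). Petrov, Vaintrob and Vologodsky proved that Getzler's Gauss-Manin connection (\cite{ge}) gives a Fontaine-Laffaille module modulo large primes, and deduced the local monodromy theorem (\cite{pvv}). The Betti side is less understood. Blanc constructed a candidate for the lattice (\cite{bl}), but the known verifications concern algebras that are connective or are built from schemes and stacks (for instance \cite{bl}, \cite{hlp}, \cite{ko}, \cite{pe}).

In this paper we construct the Hodge structure for a class of DG algebras defined by intrinsic conditions. The class includes the noncommutative K3 and abelian surfaces that carry a stability condition. We do so by producing, from the algebra itself, a smooth projective variety whose cohomology contains its periodic cyclic homology.

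\subsection{The Hodge filtration and the topological K-theory.}
Let $A$ be a smooth and proper DG algebra over $\bC$ and let $\cC=\Perf(A)$. By \cite{ka}, the Hodge filtration satisfies $\Gr^j_F HP_m(A)=HH_{m+2j}(A)$. Blanc's Chern character $K^{top}_m(A)\to HP_m(A)$ is functorial in $\cC$ and extends the algebraic one. We denote its image by $\Lambda_m(A)$.

For a smooth projective variety $Z$, the pair $(\Lambda_m(Z)\otimes\bQ,F)$ is the Hodge structure
$$\bigoplus_i H^{2i-m}(Z,\bQ(i))$$
of weight $-m$, and $\Lambda_m(Z)$ is a lattice in it (\cite{bl}, \cite{we}).

\subsection{Calabi-Yau categories and stability conditions.}
We say that $A$ is \emph{$2$-Calabi-Yau} if its linear dual is isomorphic to $A[2]$ as a bimodule. We say that it is \emph{connected} if $HH^0(A)=\bC$ and $HH^{<0}(A)=0$.

The Euler form $\chi$ of such an algebra is symmetric. The quotient $N$ of $K_0(\cC)$ by the kernel of $\chi$ is free of finite rank, because $\chi$ factors through $HH_0(A)$. By a \emph{stability condition} we mean a Bridgeland stability condition $(\zeta,\cP)$ (\cite{br}) with central charge $\zeta:N\to\bC$ which has the support property: $\|[F]\|\le \mathrm{const}\cdot|\zeta(F)|$ for all semistable $F$.

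\subsection{Statement of the main result.}
\begin{Th}\label{main}
Let $A$ be a smooth, proper, connected $2$-Calabi-Yau DG algebra over $\bC$ such that $\Perf(A)$ admits a stability condition.
\begin{enumerate}[(a)]
\item The group $\Lambda_m(A)$ is finitely generated, and $\Lambda_m(A)\otimes\bC\to HP_m(A)$ is an isomorphism.
\item The pair $(\Lambda_m(A),F)$ is a pure polarizable Hodge structure of weight $-m$.
\item The space of Hodge classes $(\Lambda_0(A)\otimes\bQ)\cap F^0$ is spanned by the Chern characters of objects. Numerically trivial classes in $K_0(A)$ have zero Chern character.
\end{enumerate}
\end{Th}

Parts (a) and (b) are consequences of the following.

\begin{Th}\label{emb}
Under the same assumptions there exist a smooth projective variety $Z$, possibly disconnected, and a DG functor $\Perf(A)\to\Perf(Z)$ which is injective on the Hochschild homology.
\end{Th}

\begin{remarks}
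\begin{enumerate}[(a)]
\item For admissible subcategories of derived categories of smooth proper varieties the Hodge structure was constructed by Perry (\cite{pe}), who also proved cases of the integral Hodge conjecture in the $2$-Calabi-Yau case. There the Hodge structure is inherited from the ambient variety, and its extension to abstract smooth and proper categories is recorded as conjectural in \cite{pe2}. We do not know whether our categories always admit an admissible embedding.
\item Theorem \ref{main} falls short of Blanc's lattice conjecture as stated in \cite{bl}, even for these algebras. We prove that the image of $K^{top}$ is a lattice, which is what the Hodge structure requires. We do not prove that the kernel is torsion.
\item We do not assume that moduli spaces of stable objects are bounded. For abstract categories, Halpern-Leistner and Robotis derive boundedness from a mass-Hom bound (\cite{hlr}), and that bound can fail (\cite{li}).
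\end{enumerate}
\end{remarks}

\subsection{An application: the Gauss-Manin connection.}
Let $S$ be a smooth connected affine variety over $\bC$. An algebraic closure of $\bC(S)$ is abstractly isomorphic to $\bC$, so the hypotheses above make sense for the geometric generic fiber of a family over $S$.

\begin{Th}\label{gm}
Let $A$ be a smooth and proper DG algebra over $\cO(S)$ whose geometric generic fiber satisfies the assumptions of Theorem \ref{main}. Then $(HP_m(A),\nabla,F)$ underlies a polarizable integral variation of Hodge structure on $S$. Over a dense open subset, the rational structure is given fiberwise by $\Lambda_m$, and $\nabla$ is a direct summand of the Gauss-Manin connection of a smooth projective morphism.
\end{Th}

In particular, the global monodromy is integral and semisimple, and the Hodge loci are algebraic by \cite{cdk}. For these families this strengthens the local monodromy theorem of \cite{pvv}.

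\subsection{Proofs.}
Smoothness of $A$ forces the existence of a non-rigid stable object (\S\ref{s:exist}). This gives a moduli space $M$ with a nondegenerate $2$-form, as in Mukai's work \cite{mu}. We do not prove that $M$ is proper, and use two substitutes. First, a complement of codimension two in $M$ embeds in a projective variety to which the universal family extends (\S\ref{s:model}). Second, rational maps from projective surfaces to $M$ can be resolved (\S\ref{s:surf}). This rests on the positivity argument of Bayer and Macr\`i (\cite{bm}).

Markman's formula for the diagonal (\cite{mar}) then shows that the top Hochschild cohomology group of $A$ acts nontrivially on the universal family. Since $HH^*(A)$ is a Frobenius algebra, this forces characteristic classes of families to detect all of $HH_*(A)$.

\section{Families of objects}
In this section we collect facts about families of objects. Until \S\ref{s:gm}, $A$ is as in Theorem \ref{main}.

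\subsection{Characteristic classes.}
The Calabi-Yau structure gives a class $\Omega\in HH_2(A)$ such that $\xi\mapsto\xi\cap\Omega$ identifies $HH^j(A)$ with $HH_{2-j}(A)$. The category of perfect bimodules is $4$-Calabi-Yau. Hence $HH^*(A)$ lives in degrees $0,\dots,4$, the group $HH^4(A)=\bC\theta$ is a line, and the product
$$HH^j(A)\times HH^{4-j}(A)\to\bC\theta$$
is a perfect pairing. Up to nonzero constants, it corresponds to the Mukai pairing $\langle\,,\rangle$ on $HH_*(A)$. Recall that the Mukai pairing of a smooth and proper category is perfect, and that adjoint functors induce adjoint maps (\cite{cw}, \cite{sh}).

A \emph{family} on a smooth variety $Y$ is an object $\cF$ of $\Perf(A\otimes Y)$. It defines a functor $\Psi_\cF=\RHom_A(\cF,-):\cC\to\Perf(Y)$. The Hochschild-Kostant-Rosenberg isomorphism decomposes the induced map into components
$$\Psi^p_\cF:HH_i(A)\to H^{p-i}(Y,\Omega^p_Y).$$
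These commute with pullback and are additive in $[\cF]\in K_0(A\otimes Y)$. For a single object $F$ we have $\Psi^0_F=\langle\ch F,-\rangle$.

Put $\cEnd(\cF)=\RHom_A(\cF,\cF)\in\Perf(Y)$. There is a trace $\tr:\cEnd(\cF)\to\cO_Y[-2]$ for which $\tr(ab)$ is a perfect graded symmetric pairing. There is also a ring homomorphism $HH^*(A)\to H^*(Y,\cEnd(\cF))$, $\xi\mapsto\xi_\cF$. Let $\at\in H^1(Y,\cEnd(\cF)\otimes\Omega^1_Y)$ be the Kodaira-Spencer class of the family. Brav and Dyckerhoff computed the $p$-form that a Hochschild class induces on the moduli stack of objects (\cite{bd}, Prop.~5.3). Pulled back to $Y$, their formula reads
\begin{equation}\label{bd}
\Psi^p_\cF(\xi\cap\Omega)=\tr(\xi_\cF\cdot\at^p),
\end{equation}
up to a nonzero constant, which we omit.

\subsection{Schur objects.}
Call $E\in\cC$ a \emph{Schur object} if $\Ext^{<0}(E,E)=0$ and $\End(E)=\bC$. By Serre duality, $\Ext^*(E,E)$ then lives in degrees $0,1,2$, and $\tr:\Ext^2(E,E)\to\bC$ is bijective. The space $\Ext^1(E,E)$ is symplectic of dimension $2-\chi(E,E)$.

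By (\cite{tv}, \S3), the stack of Schur objects is a ${\mathbb G}_m$-gerbe over an algebraic space $M^s$ which is locally of finite type. We write $\cE$ for the twisted universal family. The complex $\cEnd(\cE)$ descends to $M^s$.

\begin{lm}\label{smooth}
The space $M^s$ is smooth. The cohomology sheaves of $\cEnd(\cE)$ are $\cO$, $T_{M^s}$, $\cO$ in degrees $0,1,2$, and $\sigma=\tr(\at^2)$ is a nondegenerate $2$-form.
\end{lm}
\begin{proof}
We use the usual $T^1$-lifting argument. Represent a deformation $E_n$ of $E$ over $\bC[t]/t^{n+1}$ by a differential $d+x(t)$ on a cofibrant model. Then $(d+x)^2\equiv t^{n+1}o$ modulo $t^{n+2}$, where $o$ represents the obstruction. Differentiating gives
$$[d+x,x']\equiv(n+1)t^no \pmod {t^{n+1}}.$$
So $t^no$ is exact in $\RHom(E_n,E_n)$. Its trace $t^n\tr(o)$ therefore vanishes, and the class of $o$ is zero. Thus every tangent vector is tangent to a formal arc, and $M^s$ is smooth. The rest follows from Serre duality.
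\end{proof}

\subsection{Noetherian hearts.}
We adapt to our setting the constant families of t-structures of Abramovich and Polishchuk (\cite{ap}, \cite{po}; compare \cite{hlr}, \S2).

Let $\cA$ be the heart of a bounded t-structure on $\cC$, and assume that $\cA$ is noetherian. The t-structure extends to $D(A)=\Ind\cC$, with heart $\Ind\cA$. For smooth $Y=\Spec R$, give $D(A\otimes R)$ the t-structure detected by the forgetful functor to $D(A)$. Its heart consists of the $R$-modules in $\Ind\cA$.

Call such a module \emph{coherent} if it is a quotient of $F\otimes R$ with $F\in\cA$. Coherent modules are noetherian, by the usual proof of Hilbert's basis theorem (see \cite{az}). These notions are local on $Y$, so they make sense for every smooth variety. Pullbacks, including the derived fibers $\cF\mapsto\cF_y$, are right t-exact.

\begin{lm}\label{heart}
\begin{enumerate}[(a)]
\item An object of $D(A\otimes Y)$ is perfect if and only if it has finitely many nonzero cohomology objects and they are coherent.
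\item If $\cF$ is perfect, $y$ is a closed point and $H^i(\cF_y)=0$, then $H^i(\cF)$ vanishes near $y$.
\item Let $Y$ be projective. A coherent object on an open subset extends to a coherent object on $Y$. If $\cG$ is coherent on $Y$, then $R\Gamma(Y,\cG(k))\in\cA$ for $k\gg0$.
\end{enumerate}
\end{lm}
\begin{proof}
(a) We may take $Y=\Spec R$. Necessity holds for $A\otimes R$, hence for all perfect objects.

Conversely, let $X\in D^{\le i}$ be bounded with coherent cohomology. In $D(A)$ it is a filtered colimit of objects $C\in\cC^{\le i}$. For one of them the map $C\otimes R\to X$ is surjective on $H^i$. Iterating, we get for every $k$ a map from a perfect object to $X$ with cone in $D^{\le-k}$. By Serre duality, $\RHom(A,-)$ has finite amplitude on $\cA$. Hence the underlying complex of $R$-modules of $X$ is bounded with finitely generated cohomology. It is perfect over $R$, and therefore over $A\otimes R$ because $A$ is smooth.

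(b) Let $t_1,\dots,t_d$ be local parameters at $y$, and let $X_j$ be the derived quotient of $\cF$ by $t_1,\dots,t_j$. We show by descending induction that $H^i(X_j)=0$ near $y$. For $H=H^i(X_{j-1})$ we have $H/t_jH\subset H^i(X_j)=0$. As $H$ is noetherian, $t_j$ acts invertibly on it. But $\End(H)$ is a finite $R$-algebra, by (a) and the properness of $A$, and $t_j$ vanishes at $y$. So $H=0$ near $y$.

(c) Objects of $\cA$ are compact. Hence, as for sheaves, a coherent object $\cG$ on an open subset $j:U\hookrightarrow Y$ is a quotient of some $F\otimes\cO_U(-k)$. The image of $F\otimes\cO_Y(-k)$ in $H^0(j_*\cG)$ is an extension. Taking $U=Y$, Serre's descending induction on the cohomological degree proves the last assertion.
\end{proof}

\section{A moduli space of stable objects}
In this section we construct the space $M$ and prove a weak form of its properness. We use the standard consequences of the support property (\cite{br}, \cite{ba}):
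\begin{enumerate}[(i)]
\item the categories $\cP(\phi)$ have finite length;
\item the central charge can be deformed arbitrarily, with a locally uniform constant in the support property;
\item a stable object stays stable under small deformations.
\end{enumerate}
If $\zeta$ takes values in $\bQ(i)$ and the ray $e^{i\pi a}$ has rational slope, then the heart $\cP(a,a+1]$ is noetherian (\cite{ap}, Prop.~5.0.1).

\subsection{Existence of a non-rigid stable object.}\label{s:exist}
\begin{lm}\label{brick}
A noetherian heart $\cA\subset\cC$ contains a Schur object $B$ with $\chi(B,B)\le0$.
\end{lm}
\begin{proof}
Assume the contrary, so that all Schur objects of $\cA$ are spherical. Form the graph whose vertices are the simple objects $L_i$ of $\cA$, with $\dim\Ext^1(L_i,L_j)=-\chi(L_i,L_j)$ edges between distinct vertices.

\emph{Step 1: every finite full subgraph is a union of Dynkin diagrams.}
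Let $B\in\cA$ be a Schur object and $L\not\simeq B$ a simple object. Then one of $\Hom(B,L)$ and $\Hom(L,B)$ vanishes. If $\Hom(B,L)=0$, then $\Ext^2(L,B)=0$, and the spherical twist $T_LB$ lies in an exact sequence
$$0\to\Hom(L,B)\otimes L\to B\to T_LB\to\Ext^1(L,B)\otimes L\to0$$
in $\cA$. If $\Hom(L,B)=0$, the same applies to the inverse twist. So the reflection of $[B]$ in $[L]$ is again the class of a Schur object of $\cA$. It follows that each positive root of a Dynkin subgraph is realized by a Schur object with composition factors in that subgraph.

Now let $I$ be a minimal set of vertices violating the claim. Its graph contains an extended Dynkin diagram with vertex set $I$. Let $L_0$ be an extending vertex, and let $B$ realize the highest root of the Dynkin diagram $I\setminus\{L_0\}$. There are no nonzero maps between $B$ and $L_0$, and $\chi(B,L_0)\le-2$. A nonsplit extension of $L_0$ by $B$ is then a Schur object with $\chi\le0$, a contradiction.

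Hence $\chi$ is positive definite on the free abelian group generated by the $L_i$. In particular, there are finitely many $L_i$.

\emph{Step 2: every object of $\cA$ has finite length.}
Otherwise, since $\cA$ is noetherian, there is an object $E$ of infinite length all of whose proper quotients have finite length. Every nonzero subobject of $E$ has the same property. Its nonzero endomorphisms are injective, so it is a Schur object.

Choose a chain $E\supset E_1\supset E_2\supset\cdots$ with simple successive quotients. Then $[E_j]=[E]-x_j$, where $x_j$ is a sum of $j$ classes $[L_i]$. By Step 1, $\chi(E_j,E_j)\to\infty$. This contradicts $\chi(E_j,E_j)\le2$.

\emph{Step 3.} By Step 2, $L=\bigoplus L_i$ generates $\cC$. A minimal $A_\infty$-model of $\RHom(L,L)$ lives in nonnegative degrees, and its degree zero part is a product of copies of $\bC$. It therefore has a one-dimensional module, which is perfect because $A$ is smooth. We obtain $X\ne0$ in $\cC$ with $\Hom(L,X[j])=0$ for $j\ne0$.

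The lowest cohomology object of $X$ has a simple subobject, so it sits in degree $0$. The highest one has a simple quotient, so by Serre duality it sits in degree $-2$. This is absurd.
\end{proof}

\begin{pr}\label{stable}
Every stability condition on $\cC$ has a stable object $E$ with $\chi(E,E)\le0$.
\end{pr}
\begin{proof}
A nearby stability condition has a noetherian heart. By Lemma \ref{brick}, $M^s$ has a component of positive dimension. Choose a connected affine \'etale chart $U$ of it with an untwisted universal family $\cE$. By \eqref{bd} and Lemma \ref{smooth}, $\Psi^2_\cE(\Omega)\ne0$.

Suppose that all stable objects have $\chi(E,E)>0$. Non-isomorphic stable objects of the same phase have $\chi\le0$, so a stable object is determined by its class and its phase. Thus there are countably many of them. Let $k_0\subset\bC$ be a countable algebraically closed field over which they are all defined, along with $A$, $\Omega$, $U$ and $\cE$.

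Take a $k_0$-generic point $x\in U(\bC)$. The object $\cE_x$ is an iterated extension of stable objects, so its class in $K_0(A)$ comes from $K_0(A_{k_0})$. Spreading out, we find a smooth $k_0$-variety $V$ dominating $U_{k_0}$ such that $[\cE_V]$ comes from $K_0(A_{k_0})$. Then $\Psi^2_\cE(\Omega)$ pulls back to zero on $V$, a contradiction.
\end{proof}

\subsection{The space $M$.}
Start with $E$ as in Proposition \ref{stable}. For all nearby stability conditions, the semistable objects $F$ with $|\zeta(F)|\le|\zeta(E)|$ have classes in a fixed finite set. So we can deform $\zeta$ to a $\bQ(i)$-valued central charge such that $E$ stays stable and every such $F$ of the same phase has class proportional to $[E]$. Multiplying $\zeta$ by an element of $\bQ(i)$, we may assume that $E$ has phase $1$.

Now replace $E$ by a stable object of phase $1$ with minimal $|\zeta|$, and put $w=[E]$. Then $\chi(w,w)\le0$, and \emph{every object of $\cP(1)$ of class $w$ is stable}.

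From now on $\cA=\cP(0,1]$. Let $r$ be a positive multiple of $\operatorname{Im}\zeta$ of the form $r=\chi(P,-)$ with $P\in K_0(\cC)$. Then $r\ge0$ on $\cA$, and the objects of $\cA$ with $r=0$ are those of $\cP(1)$. They have finite length, and the stable ones are simple.

\begin{lm}
The objects of $\cP(1)$ of class $w$ are the closed points of a separated open subspace of $M^s$.
\end{lm}
\begin{proof}
By the support property, for small $\epsilon>0$ every object of class $w$ whose Harder-Narasimhan phases lie in $(1-\epsilon,1+\epsilon)$ is semistable. Choose such an $\epsilon$ with $\tan\pi\epsilon\in\bQ$. Let $\cF$ be a family with $\cF_y\in\cP(1)$ of class $w$. Apply Lemma \ref{heart}(b) to the heart $\cP(1-\epsilon,2-\epsilon]$. It shows that all fibers near $y$ have phases $>1-\epsilon$. The same argument for $\cC^{op}$ and the dual family shows that they have phases $<1+\epsilon$. This proves openness.

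A nonzero map between two objects of this subspace is invertible. This holds at closed points by Schur's lemma, hence at all points. Given two families over a discrete valuation ring which are generically isomorphic, rescale the isomorphism to a generator of the module of homomorphisms. Since negative Ext groups vanish, it is nonzero on the special fiber, hence invertible. This proves separatedness.
\end{proof}

Let $M$ be the connected component of this subspace containing $E$. It is smooth and irreducible of dimension $2n=2-\chi(w,w)\ge2$. By Lemma \ref{heart}(b), a family all of whose fibers belong to $M$ is a coherent object.

\subsection{Maps from surfaces.}\label{s:surf}
\begin{pr}\label{surf}
Let $Y$ be a smooth projective surface, and let $\cG$ be a family on a dense open subset $V\subset Y$ with fibers in $M$. Then, after finitely many blow-ups of points of $Y$, the map $V\to M$ extends to $Y$.
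\end{pr}
\begin{proof}
Extend $\cG$ to a coherent object on $Y$, divide by its torsion, and shrink $V$ accordingly. The restriction of $\cG$ to a divisor is then coherent. All fibers $\cG_y$ have class $w$. Put $\rho(y)=r(H^0(\cG_y))$.

\emph{Step 1: if $\rho(y)=0$, the map extends over $y$.}
Let $f:(C,c)\to(Y,y)$ be a smooth pointed curve with $f(C\setminus c)\subset V$. The fiber at $c$ of $H^0(f^*\cG)/\text{torsion}$ lies in $\cA$ and has class $w$, so it is a point of $M$. It is also a quotient of the finite length object $H^0(\cG_y)$. Thus the limits along all such curves exist and lie in a finite set $\Sigma\subset M$.

Choose a quasi-compact open subspace of $M$ containing $\Sigma$ and the image of $V$, and compactify it (\cite{clo}). The closure of the graph is proper and birational over $Y$, and its fiber over $y$ is contained in $\Sigma$. By Zariski's main theorem it is an isomorphism near $y$.

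\emph{Step 2: the class $\ell=c_1(\RHom_A(P,\cG))$ is nef.}
The virtual complex $\RHom_A(P,\cG)$ has rank $r(w)=0$. So, for a curve $C\subset Y$ and any $k$,
$$\ell\cdot C=r\bigl(R\Gamma(Y,\cG|_C(k))\bigr).$$
This is nonnegative by Lemma \ref{heart}(c). In particular $\ell^2\ge0$.

\emph{Step 3: if $\rho(y)>0$, blowing up $y$ decreases $\ell^2$.}
Let $\pi:Y'\to Y$ be the blow-up and $D$ its exceptional curve. Put $\cG'=H^0(\pi^*\cG)/\text{torsion}$. The corresponding class is $\ell'=\pi^*\ell-aD$ for some $a\in\bZ$, so $\ell'^2=\ell^2-a^2$.

The torsion of $\cG'|_D$ has finite support. Hence $\cG'_{y'}\in\cA$ for general $y'\in D$, and $r(\cG'_{y'})=0$. Take a smooth curve $C\subset Y$ through $y$ whose strict transform $C'\simeq C$ passes through $y'$. The map $\cG|_C\to\cG'|_{C'}$ is surjective, and its kernel $Q$ is supported at $y$. We have
$$a=\ell\cdot C-\ell'\cdot C'=r(\Gamma(Q)).$$
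The exact sequence $\Gamma(Q)\to H^0(\cG_y)\to\cG'_{y'}\to0$ gives $a\ge\rho(y)>0$.

Since $\ell^2$ is a nonnegative integer, after finitely many blow-ups $\rho$ vanishes everywhere. Then Step 1 applies at every point.
\end{proof}

\section{Characteristic classes of the universal family}
In this section we prove Theorem \ref{emb}.

\subsection{A projective model.}\label{s:model}
The underlying complex of $\cE$ is a nonzero twisted perfect complex on $M$. One of its cohomology sheaves has positive rank. Let $W$ be the double dual of that sheaf. On the open set $M_1$ where $W$ is locally free, whose complement has codimension at least $2$, the family $\cF=\cE\otimes W^\vee$ is untwisted. \'Etale locally it is a direct sum of copies of $\cE$.

\begin{lm}\label{model}
There are an open subspace $M^\circ\subset M_1$, whose complement in $M$ has codimension at least $2$, and an open embedding of $M^\circ$ into a smooth projective variety $Z_0$. The family $\cF|_{M^\circ}$ extends to $Z_0$.
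\end{lm}
\begin{proof}
Let $Z_0$ be a smooth projective compactification of a dense affine open subset $U\subset M_1$. Extend $\cF|_U$ to $Z_0$ by Lemma \ref{heart}(c). The form $\Psi^2(\Omega)$ of this extension restricts to a nonzero multiple of $\sigma$. So $\sigma^n$ extends to a regular top form on $Z_0$.

The birational map $M_1\dashrightarrow Z_0$ is defined at all points of codimension one. It is \'etale there, because $\sigma^n$ vanishes nowhere on $M$. Let $M^\circ$ be the locus where it is defined and \'etale. A separated \'etale birational morphism is an open embedding. Now apply Lemma \ref{heart}(c) to $\cF|_{M^\circ}$.
\end{proof}

We keep the notation $\cF$ for this extension. For a vector bundle on $M$, restriction to $M^\circ$ is injective on $H^0$ and on $H^1$.

\subsection{The action of the top Hochschild class.}
We use the following result of Markman (\cite{mar}, Lemma 4). Let $V_{-1}\to V_0\to V_1$ be a complex of vector bundles on a smooth variety, with the first map generically injective. Assume that the cokernel of the second map and the cokernel of the transpose of the first map are line bundles on a smooth subvariety $\Gamma$ of pure codimension $2n\ge2$. Assume also that $V=V_0-V_1-V_{-1}$ has rank $2n-2$. Then
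\begin{equation}\label{markman}
c_{2n}(V)=[\Gamma],\qquad c_{2n-1}(V)=0.
\end{equation}

\begin{pr}\label{tau}
\begin{enumerate}[(a)]
\item There is a family $\cF'$ on a smooth projective variety $Z'$ such that $\tr(\theta_{\cF'})\ne0$ in $H^2(Z',\cO)$.
\item The class $\tau=\tr(\theta_\cE)\in H^2(M,\cO)$ is nonzero.
\end{enumerate}
\end{pr}
\begin{proof}
(a) Let $U'\to M$ be a connected affine \'etale chart on which $\cE$ is untwisted. Extend it to a family $\cF'$ on a smooth projective compactification $Z'$. Let $V$ be the complex on $Z'\times Z'$ with fibers $\RHom(\cF'_x,\cF'_y)[1]$.

Over $U'\times U'$, it is represented by three vector bundles in degrees $-1,0,1$, and has rank $2n-2$. It is symmetric under duality and the exchange of the factors. Its top cohomology sheaf has fibers $\Hom(\cF'_y,\cF'_x)^*$, which have dimension at most one. The pullback of this sheaf to a scheme is a line bundle precisely when the two families are locally isomorphic there. So it is a line bundle on the smooth closed subscheme $\Gamma=U'\times_MU'$, and \eqref{markman} holds on $U'\times U'$.

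Consider the projection of rings
$$H^*(Z'\times Z',\bC)\longrightarrow \bigoplus_{q,p}H^{0,q}(Z')\otimes H^{p,0}(Z').$$
It kills the classes that vanish on $U'\times U'$, since these are Gysin images from the boundary divisors. So \eqref{markman} holds in the target, with $\Gamma$ replaced by its closure.

The image of $[\overline\Gamma]$ is nonzero. Indeed, $\sigma$ extends to $Z'$ by \eqref{bd}, its two pullbacks to $\Gamma$ agree, and therefore
$$\int_{\overline\Gamma}\mathrm{pr}_1^*\sigma^n\wedge \mathrm{pr}_2^*\bar\sigma^n\ne0.$$

On the other hand, $V[-1]$ is the image of the diagonal bimodule under the product of $\Psi_{\cF'}$ and a functor $\cC^{op}\to\Perf(Z')$. By the K\"unneth formula for the Hochschild homology, the image $b_p$ of $\ch_p(V)$ lies in
$$\Psi^0_{\cF'}(HH_{-p}(A))\otimes H^{p,0}(Z').$$
Hence $b_p=0$ for $p>2$. If $\tr(\theta_{\cF'})=0$, then also $b_2=0$ by \eqref{bd}, and $c_k(V)$ maps to $b_1^k/k!$. Then $c_{2n-1}(V)=0$ forces $c_{2n}(V)=0$ in the target, a contradiction.

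(b) Let $Y\subset Z'$ be a general complete intersection surface. By the Lefschetz theorem, $\tr(\theta_{\cF'})$ is nonzero on $Y$. By Proposition \ref{surf}, after blowing up $Y$ we have a morphism $g:Y\to M$. The pulled back gerbe is generically trivial, hence trivial. So $g^*\cE$ gives an untwisted family $\cG$ which agrees with $\cF'|_Y$ on a dense open subset.

Lift $\theta\cap\Omega\in\Gr_F^{-1}HP_0(A)$ to $x\in HP_0(A)$. The components of $\Psi_\cG(x)$ and $\Psi_{\cF'|_Y}(x)$ in $H^2(Y,\bC)$ agree on that open subset. They therefore differ by a combination of classes of curves, and have the same image in $H^2(Y,\cO)$. Thus $g^*\tau=\tr(\theta_{\cF'})|_Y\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{emb}.}
\begin{lm}\label{scalar}
Let $\xi\in HH^j(A)$ with $j\in\{1,2\}$, and put $x=\xi\cap\Omega$. Assume that $\Psi^0_\cF(x)=0$ and $\Psi^1_\cF(x)=0$. Then $\xi_\cE=a\cdot1$ for some $a\in H^j(M,\cO)$. If $j=2$, then $x\in\bC\cdot\ch(E)$.
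\end{lm}
\begin{proof}
By \eqref{bd} we have $\tr(\xi_\cE)=0$; for $j=1$ this holds for degree reasons. So $\xi_\cE$ lifts to the truncation $\cEnd(\cE)^{\le1}$, and has an image $\bar\xi\in H^{j-1}(M,T_M)$.

On $M^\circ$, the class $\Psi^1_\cF(x)$ is obtained by applying to $\xi_\cE$ the morphism
$$\cEnd(\cE)\to\Omega^1[-1],\qquad b\mapsto\tr((b\otimes1)\at_\cF).$$
On $\cEnd(\cE)^{\le1}$ this morphism factors through $T_M[-1]$. The induced map $T_M\to\Omega^1_M$ can be computed \'etale locally, where it is a nonzero multiple of the contraction with $\sigma$. Hence $\bar\xi$ vanishes on $M^\circ$, and so on $M$. This gives $\xi_\cE=a\cdot1$.

Let $j=2$. Take $\eta\in HH^2(A)$ with $\langle\ch E,\eta\cap\Omega\rangle=0$. The function $\tr(\eta_\cE)$ is proportional to $\Psi^0_\cF(\eta\cap\Omega)$, which is regular on $Z_0$. So it is constant, and it vanishes at $E$. Therefore $\tr((\xi\eta)_\cE)=a\tr(\eta_\cE)=0$. Since $\tau\ne0$, we get $\xi\eta=0$, that is, $\langle x,\eta\cap\Omega\rangle=0$. So $x$ is orthogonal to the orthogonal complement of $\ch E$, as required.
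\end{proof}

The space $HH_*(A)$ is finite-dimensional. It therefore suffices to show that every nonzero homogeneous class $x=\xi\cap\Omega$ is detected by a family on some smooth projective variety. We then take a finite disjoint union. Let $\xi\in HH^j(A)$, and choose $\eta$ with $\xi\eta=\theta$.

\emph{Case $j=0$.} The form $\Psi^2_\cF(\Omega)$ is a nonzero multiple of $\sigma$.

\emph{Case $j=4$.} This is Proposition \ref{tau}(a).

\emph{Case $j=2$.} If $\Psi_\cF(x)=0$, then $x$ is a multiple of $\ch E$ by Lemma \ref{scalar}. Since $w\ne0$, there is an object $F$ with $\chi(F,E)\ne0$, and $\Psi_F$ detects $x$.

\emph{Case $j=1$.} Suppose that $\Psi_\cF(x)=0$. Then $\xi_\cE=a\cdot1$ with $a\in H^1(M,\cO)$. By \eqref{bd}, the restriction of $\Psi^2_\cF(x)$ to $M^\circ$ is a nonzero constant times $a\sigma$. As $\sigma:\cO\to\Omega^2$ is split injective, $a$ vanishes on $M^\circ$, hence on $M$. So $\theta_\cE=\xi_\cE\eta_\cE=0$, contradicting Proposition \ref{tau}(b).

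\emph{Case $j=3$.} The autoequivalences of $\cC$ form a group scheme, locally of finite type, with Lie algebra $HH^1(A)$ (\cite{tv}, \S3). It is smooth, as we are in characteristic zero. Choose an affine \'etale neighborhood $(G,e)$ of the identity carrying a universal bimodule. Acting on $\cF'$, we obtain a family $\cG$ on $G\times Z'$.

Along $e\times Z'$, the Kodaira-Spencer class of $\cG$ in the direction $\eta\in T_eG$ is $\eta_{\cF'}$. By \eqref{bd}, contracting $\Psi^1_\cG(x)$ with $\eta$ gives $\pm\tr(\theta_{\cF'})\ne0$. By additivity, one of the cohomology objects of $\cG$ detects $x$. By Lemma \ref{heart}(c), that object extends to a smooth projective compactification of $G\times Z'$. \qed

\section{The Hodge structure and the Gauss-Manin connection}
In this section we deduce Theorems \ref{main} and \ref{gm}.

\subsection{Proof of Theorem \ref{main}.}\label{s:main}
Let $\Psi:\cC\to\Perf(Z)$ be as in Theorem \ref{emb}, and let $\Phi$ be its left adjoint. By adjointness, $\Phi$ is surjective on the Hochschild homology. By the degeneration theorem, $\Phi$ is surjective on $HP_m$, while $\Psi$ is injective on $HP_m$ and strictly compatible with $F$. Thus $\Psi$ identifies $HP_m(A)$, as a filtered space, with the image of the endomorphism $\Psi\Phi$ of $HP_m(Z)$.

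This endomorphism preserves $\Lambda_m(Z)$ and $F$, so it is a morphism of Hodge structures. Its image is a rational Hodge substructure, hence pure and polarizable. Finally,
$$\Phi(\Lambda_m(Z))\subset\Lambda_m(A)\subset\Psi^{-1}(\Lambda_m(Z)).$$
The group on the right is a lattice in $HP_m(A)$, and the group on the left spans $HP_m(A)$. This proves (a) and (b). Note that we have used only the conclusion of Theorem \ref{emb}.

For (c), it suffices to show that a Hodge class $x$ with $\Psi_F(x)=0$ for all objects $F$ is zero. Indeed, the dimension of the space of Hodge classes is then at most that of the span of the Chern characters, and the statement on numerically trivial classes is a special case.

Consider the Hodge class $\Psi_\cF(x)$ on $Z_0$. Its component in $H^0$ vanishes by assumption. For a smooth projective curve $C\to Z_0$, the functor $R\Gamma(C,\Psi_\cF(-)|_C)$ is corepresentable, so it kills $x$. By Riemann-Roch, the component of $\Psi_\cF(x)$ in $H^2(Z_0,\bQ(1))$ has degree zero on every curve. It is a divisor class by the Lefschetz theorem on $(1,1)$-classes, so it vanishes.

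By Lemma \ref{scalar}, the image of $x$ in $\Gr^0_FHP_0(A)=HH_0(A)$ is a multiple of $\ch E$. Both classes have Hodge type $(0,0)$, so $x$ is a multiple of $\ch E$ in $HP_0(A)$. As $E$ is numerically nontrivial, $x=0$. \qed

\subsection{Proof of Theorem \ref{gm}.}\label{s:gm}
The relative Hochschild homology of $A$ is locally free, and the Hodge-to-de Rham spectral sequence degenerates (\cite{mat}). So $F$ is a filtration by subbundles.

Apply Theorem \ref{emb} to the geometric generic fiber and spread out. We obtain a dense open subset $S^\circ\subset S$, a finite \'etale cover $\pi:S'\to S^\circ$, a smooth projective morphism $f:Z\to S'$, and $S'$-linear adjoint functors $\Psi,\Phi$. After shrinking $S^\circ$, the functor $\Psi$ is injective on the Hochschild homology of every fiber.

The Gauss-Manin connection is natural for $S'$-linear functors, and for $Z/S'$ it is the classical one (\cite{ge}; see also \cite{pvv}, \S3). By \S\ref{s:main}, the filtered flat bundle $\pi^*HP_m(A)$ is therefore the image of the endomorphism $\Psi\Phi$ of the variation of Hodge structure
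$$\bigoplus_iR^{2i-m}f_*\bQ(i).$$
The rational structure of the fiber over $s'$ is $\Lambda_m(A_{\pi(s')})\otimes\bQ$. It depends only on $\pi(s')$, so it descends to $S^\circ$.

The resulting variation on $S^\circ$ embeds in $\bigoplus_iR^{2i-m}(\pi f)_*\bQ(i)$. Hence it is integral and polarizable, and it is a direct summand by Deligne's semisimplicity theorem. Since $\nabla$ is defined on all of $S$, the local system extends to $S$. By the removable singularity theorem for period maps (\cite{sc}), so does the polarized variation. Its Hodge filtration is $F$, because the two filtrations by subbundles agree on $S^\circ$. \qed

\end{document}
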